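\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Exterior squares in degree six]{Exterior squares in degree six and a triple product $L$-function on $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F70, 11F72, 11M32}
\keywords{Meromorphic continuation, Kuznetsov formula, double Dirichlet series}

\begin{abstract}
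We show that the exterior square of an unramified Euler product of degree six is meromorphic on $\mathbb C$, provided that its twists by automorphic forms on $PGL(2)$ are entire of finite order and satisfy the expected functional equation. The Euler product is not assumed to be automorphic. We deduce that for a Hecke--Maass cusp form $\pi$ for $SL(3,\mathbb Z)$, the degree $15$ $L$-function $L(s,\pi,\wedge^2\Sym^2)$ and the triple product $L(s,\pi\times\pi\times\wt\pi)$ are meromorphic on $\mathbb C$. Earlier methods give this when $\pi$ is self-dual.
\end{abstract}
\maketitle

\section{Introduction}

Langlands \cite{La} conjectured that the Euler product $L(s,\pi,r)$, attached to a cusp form $\pi$ and a representation $r$ of the dual group, always continues meromorphically to the complex plane. Few cases are known for Maass forms, which have no Galois representations to help. Let $\pi$ be generated by a Hecke--Maass cusp form for $SL(3,\mathbb Z)$. Rankin--Selberg theory continues
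$$L(s,\pi),\qquad L(s,\pi\times\pi),\qquad L(s,\pi\times\wt\pi),$$
and so covers the irreducible $r$ of dimensions $3$, $6$ and $8$. To our knowledge, the literature covers no other nontrivial irreducible $r$ for general $\pi$. The next cases occur in triple products. In particular,
\begin{equation}\label{eq:triple}
L(s,\pi\times\pi\times\wt\pi)=L(s,\pi,\wedge^2\Sym^2)\,L(s,\pi)\,L(s,\wt\pi\times\wt\pi),
\end{equation}
where $\wedge^2\Sym^2$ is irreducible of dimension $15$, with highest weight $(3,1,0)$.

A self-dual $\pi$ is an adjoint lift from $GL(2)$ \cite{Ra}, and then Kim's symmetric fourth power lift \cite{Kim2} expresses each factor in \eqref{eq:triple} through Rankin--Selberg $L$-functions. For general triple products on $GL(3)$, a preprint of Getz \cite{Ge} announces continuation to $\re s>1/2$, assuming temperedness at all places and some local hypotheses. Getz, Gu, Hsu and Leslie \cite{GGHL} give an approach which depends on a conjectural summation formula.

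The degree $15$ case would follow if $\Sym^2\pi$ were automorphic on $GL(6)$. The converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS} requires twists by $GL(m)$ for all $m\le4$, whereas Eisenstein series supply them for $m\le 2$. We show that these are enough to continue the exterior square.

Let $\Pi$ be a collection of complex numbers $\mu_{v,1},\dots,\mu_{v,6}$, one sextuple for each place $v$ of $\mathbb Q$, with $\sum_i\mu_{v,i}=0$ and with $\re\mu_{v,i}$ bounded uniformly in $v$. Negating them gives $\wt\Pi$. Put $\alpha_{p,i}=p^{-\mu_{p,i}}$ and, for $\re s$ large,
$$L(s,\Pi,\wedge^2)=\prod_p\prod_{i<j}(1-\alpha_{p,i}\alpha_{p,j}p^{-s})^{-1}.$$
Let $\cA$ consist of the cuspidal representations of $PGL(2,\mathbb A_{\mathbb Q})$ and the Eisenstein representations $\chi|\cdot|^{it}\boxplus\overline\chi|\cdot|^{-it}$, with $\chi$ a primitive Dirichlet character and $t$ real. For $\tau\in\cA$, of conductor $q_\tau$, set
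$$L_v(s,\Pi\times\tau)=\prod_{i=1}^6L(s+\mu_{v,i},\tau_v).$$
We write $L$ for the product over the finite places and $\Lambda$ for the product over all places.

\begin{thm}\label{thm:main}
Suppose that for every $\tau\in\cA$, the functions $L(s,\Pi\times\tau)$ and $L(s,\wt\Pi\times\tau)$ are entire of finite order, and
\begin{equation}\label{eq:FE}
\Lambda(s,\Pi\times\tau)=q_\tau^{3-6s}\Lambda(1-s,\wt\Pi\times\tau).
\end{equation}
Then $L(s,\Pi,\wedge^2)$ continues meromorphically to $\mathbb C$. Each of its poles lies in $\frac13\mathbb Z$ or is a zero of $\zeta(3s-1)$.
\end{thm}

\begin{thm}\label{thm:GL3}
Let $\pi$ be generated by a Hecke--Maass cusp form for $SL(3,\mathbb Z)$. Then $L(s,\pi,\wedge^2\Sym^2)$ and $L(s,\pi\times\pi\times\wt\pi)$ continue meromorphically to $\mathbb C$. Each pole lies in $\frac13\mathbb Z$ or is a zero of $\zeta(3s-1)$. In particular, there are no non-real poles with $\re s\ge2/3$.
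\end{thm}

Theorem \ref{thm:GL3} is unconditional. We do not prove a functional equation or that the number of poles is finite, and we do not treat ramified $\pi$.

The proof realizes the exterior square as a residue of a double Dirichlet series, which we continue using two reflections and convexity. This strategy is due to Bump, Friedberg and Hoffstein \cite{BFH1}; see also Diaconu, Goldfeld and Hoffstein \cite{DGH}. The closest precedent is \cite{BFH2}, where the symmetric square on $GL(3)$ is obtained from a sum of quadratic twists. Our twists run over forms on $PGL(2)$ of all levels. Quadratic reciprocity is replaced by the exchange of the level with its complementary divisor in the Kuznetsov formula, a device of Deshouillers and Iwaniec \cite{DI} which was also used by Baluyot, Chandee and Li \cite{BCL}. As in the reciprocity formula of Blomer and Khan \cite{BK}, we apply the Kuznetsov formula only where all series converge absolutely.

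In \S\ref{sec:setup} we deduce Theorem \ref{thm:main} from Proposition \ref{prop:main} and outline the proof of the latter, which occupies \S\ref{sec:kuz} to \S\ref{sec:proof}. The main new ingredient is the series \eqref{eq:K}, together with the identity for Schur functions in \S\ref{sec:local}. Theorem \ref{thm:GL3} is proved in \S\ref{sec:GL3}.

\section{Initial setup}\label{sec:setup}

Until the end of \S\ref{sec:proof} we assume the hypotheses of Theorem \ref{thm:main}. They are symmetric in $\Pi$ and $\wt\Pi$.

The generic unitary representations $\rho$ of $PGL(2,\mathbb R)$ are the principal and complementary series $(t,\epsilon)$, with spectral parameter $t$ and parity $\epsilon=\pm1$, and the discrete series of even weight $k\ge2$. We put $t_k=-i(k-1)/2$ and regard the discrete series as the point $(t_k,1)=(t_k,-1)$. Write $|\rho|=1+|t|$. For $y>0$ let
$$\cJ_\rho(y)=\frac{\pi i}{\sinh\pi t}(J_{2it}-J_{-2it})(4\pi\sqrt y),\qquad
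\cJ_\rho(-y)=\frac{\epsilon\pi i}{\sinh\pi t}(I_{2it}-I_{-2it})(4\pi\sqrt y).$$
These are even entire functions of $t$, equal at $t=t_k$ to $2\pi i^kJ_{k-1}(4\pi\sqrt y)$ and $0$. We have $\cB\cJ_\rho=t^2\cJ_\rho$, where $\cB=-(y\partial_y)^2-4\pi^2y$. Define
$$\int h\,d\rho=\sum_{\epsilon}\int_{\mathbb R}h(t,\epsilon)\frac{t\tanh\pi t}{4\pi^2}\,dt+\sum_k\frac{k-1}{2\pi^2}h(t_k),$$
$$\hat\phi(\rho)=\int_{\mathbb R^\times}\phi(y)\cJ_\rho(y)\frac{dy}{2|y|},\qquad
\check h(y)=\int h(\rho)\cJ_\rho(y)\,d\rho .$$

For an integer $B\ge1$, let $\cH_B$ be the space of functions $h$, defined on the discrete series and for $|\im t|\le B$, which are even and holomorphic in $t$ and are $O_n(|\rho|^{-n})$ for every $n$. When $t_k$ lies in the strip, both $h(t_k,1)$ and $h(t_k,-1)$ are required to equal the value in weight $k$.

\begin{lem}\label{lem:bessel}
\textup{(a)} If $\phi\in C_c^\infty(\mathbb R^\times)$, then $\hat\phi\in\cH_B$ for every $B$.

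\textup{(b)} If $h\in\cH_B$, then $(y\partial_y)^j\check h(y)$ is $O_j(|y|^B)$ for $|y|\le1$ and $O_j(|y|^{1+j/2})$ for $|y|\ge1$.

\textup{(c)} If $h\in\cH_B$, $10\le\re w\le B$ and $\phi=|y|^{-w/2}\check h$, then $\hat\phi(\rho)\ll|\rho|^{10-\re w}$ for unitary $\rho$.
\end{lem}

Write $\mu_i=\mu_{\infty,i}$ and $g(s,\rho)=L_\infty(s,\Pi\times\rho)/L_\infty(1-s,\wt\Pi\times\rho)$. The reflection and duplication formulas give
\begin{equation}\label{eq:g}
g(s,\rho)=\prod_{j=1}^6\frac{2\,\Gamma(s+\mu_j+it)\Gamma(s+\mu_j-it)}{(2\pi)^{2(s+\mu_j)}}\big(\epsilon\cosh\pi t+\cos\pi(s+\mu_j)\big).
\end{equation}
This also holds for the discrete series, with $t=t_k$. By Stirling's formula, multiplication by $g(s,\cdot)$ preserves $\cH_B$ when $B<\re s-\max_j|\re\mu_j|$.

Let $N$ be a large integer and put
$$P(s,X)=\prod_{j=1}^6\prod_{n=0}^N\big((s+\mu_j+n)^2+X\big).$$
Then $P(s,t^2)g(s,\rho)$ has no poles with $|\im t|<\re s+N-\max_j|\re\mu_j|$. For $\phi\in C_c^\infty(\mathbb R^\times)$ define
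$$W(s)=\int P(s,t^2)g(s,\rho)\hat\phi(\rho)\,d\rho,$$
which is holomorphic for $\re s>-N/2$. Theorem \ref{thm:main} rests on the following two statements, in which $N$ is large in terms of $\Pi$.

\begin{prop}\label{prop:main}
The function $(3s-1)\zeta(6s-1)L(2s,\Pi,\wedge^2)W(s)$ continues holomorphically to $\re s>-N/20$.
\end{prop}

\begin{lem}\label{lem:W}
If $\re s>-N/20$ and $6s\notin\mathbb Z$, then $W(s)\ne0$ for some $\phi$.
\end{lem}

Indeed, choosing $\phi$ with $W\not\equiv0$ shows that $L(2s,\Pi,\wedge^2)$ is meromorphic for $\re s>-N/20$. Varying $\phi$ shows that it is regular there unless $6s\in\mathbb Z$ or $\zeta(6s-1)=0$. Since $N$ is arbitrary, Theorem \ref{thm:main} follows. Lemmas \ref{lem:bessel} and \ref{lem:W} are proved in Appendix \ref{app}.

\subsection{Outline of the proof of Proposition \ref{prop:main}}
Our series is roughly
$$\sum_{\tau\in\cA}h(\tau_\infty)\,q_\tau^{-w}L(s,\Pi\times\tau),$$
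with harmonic weights. Equation \eqref{eq:FE} gives it a symmetry $(s,w)\mapsto(1-s,w+6s-3)$. The Kuznetsov formula writes it as a diagonal term, with a pole at $w=1$, plus a sum of Kloosterman sums. In that sum the levels combine into a divisor function of the modulus, which gives a second symmetry $(s,w)\mapsto(s+w/2,-w)$.

The two reflections generate a dihedral group of order $12$. Applying them alternately, we continue the series through a chain of sectors of total angle greater than $\pi$. Convexity then fills in the middle, and the exterior square appears in the residue at $w=1$.

For the rough series above the second symmetry is only approximate, because the coefficients of $L(s,\Pi\times\tau)$ are not products of coefficients. We need correction factors which make the second symmetry exact and preserve the first.

\medskip
\noindent{\bf Remarks on notation.} The letter $C$ denotes a large constant depending only on $\Pi$, which may change between occurrences. Implied constants may depend on $\Pi$, $N$ and the test functions, and are locally uniform in $s$ and $w$. They never depend on $p$ or $\tau$. We write $s_\nu$ for the Schur polynomial of a partition $\nu$, and $\sigma_w(n)=\sum_{d\mid n}d^w$.

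\section{The Kuznetsov formula}\label{sec:kuz}

We first record the local weights coming from oldforms. Fix $\tau\in\cA$ and a prime $p$, and let $p^c\,\|\,q_\tau$. If $c=0$, let $\lambda$ be the Hecke eigenvalue at $p$. It is real, and $|\lambda|\le p^{1/4}+p^{-1/4}$. If $c=1$, then $L(s,\tau_p)=(1\mp p^{-1/2-s})^{-1}$ and we put $\lambda=\pm(p^{1/2}+p^{-1/2})$. If $c\ge2$, then $L(s,\tau_p)=1$. Define $U_m$ by $\sum_mU_mX^m=(1-\lambda X+X^2)^{-1}$, with $U_{-1}=0$, and put
$$\kappa_0=p+1-\frac{p\lambda^2}{p+1},\qquad\kappa_1=\frac p{1-p^{-2}}.$$
Thus $\kappa_0\gg p$ if $c=0$, and $\kappa_0=0$ if $c=1$. Set $\beta_p(a,m)=0$ for $a<c$, and otherwise
\begin{equation}\label{eq:beta}
\beta_p(a,m)=\begin{cases}\kappa_0U_m,&a=0,\\ U_m-\frac{p\lambda}{p+1}U_{m-1},&a=1,\\ \kappa_1p^{-a}\,\mathbf 1_{m=0},&a\ge2.\end{cases}
\end{equation}
When $c=1$ we have $\beta_p(1,m)=(\pm p^{-1/2})^m$. Finally let
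$$b_\tau(\ell,m)=\prod_p\frac{\beta_p(v_p(\ell),v_p(m))}{\beta_p(v_p(q_\tau),0)}.$$
This vanishes unless $q_\tau\mid\ell$, and is $O((\ell m)^C)$.

\begin{lem}\label{lem:kuz}
There is a positive measure $d\tau$ on $\cA$, giving mass $O(X^C)$ to the set $q_\tau|\tau_\infty|\le X$, such that for $\ell,m\ge1$ and $h\in\cH_1$,
\begin{equation}\label{eq:kuz}
\int_{\cA}h(\tau_\infty)b_\tau(\ell,m)\,d\tau=\mathbf 1_{m=1}\int h\,d\rho+\sum_\pm\sum_{\ell\mid r}\frac{S(\pm m,1;r)}r\,\check h\Big(\pm\frac m{r^2}\Big).
\end{equation}
If $\phi$ is as in Lemma \ref{lem:bessel}\textup{(a)} or \textup{(c)}, the same formula holds with $(h,\check h)$ replaced by $(\hat\phi,\phi)$ and with the first term on the right omitted.
\end{lem}

\begin{proof}
These are the two directions of the Kuznetsov formula for $\Gamma_0(\ell)$, with both signs and the Petersson formula added together; see \cite{DI} and \cite[\S3]{BK}. The measure $d\tau$ gives each $\tau$ its usual weight at level $q_\tau$, and its polynomial growth follows by taking $m=1$ and $h\ge0$. We only have to compute the sum, over an orthonormal basis of the vectors of level $\ell$ in $\tau$, of the $m$th Fourier coefficient times the conjugate of the first.

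This sum factors over primes. Let $p^a\,\|\,\ell$ with $a\ge c$. The invariant norm in the Kirillov model of $\tau_p$ is that of $L^2(\mathbb Q_p^\times)$. The vectors of level $p^a$ are spanned by translates of the newvector. Hence $f\mapsto\sum_mf(p^m)X^m$ identifies them isometrically with the subspace
$$V=\{F/F_0:\deg F\le a-c\}$$
of the Hardy space of the unit disc, where $F_0(p^{1/2-s})=L(s,\tau_p)^{-1}$. Let $k_0\in V$ be the reproducing kernel at $0$. The local sum at $p^m$ is $p^{m/2}$ times the coefficient of $X^m$ in $k_0$, divided by the index of $\Gamma_0(p^a)$.

If $a\ge2$, then $1\in V$ and $k_0=1$. If $a=c\le1$, then $k_0=\|1/F_0\|^{-2}/F_0$. Here $\|1/F_0\|^{-2}$ equals $(1-p^{-2})\kappa_0/(p+1)$ for $c=0$, and $1-p^{-2}$ for $c=1$. If $a=1$ and $c=0$, then $V$ is the orthogonal complement of the multiples of the Blaschke product $X^2F_0(1/X)/F_0(X)$, so
$$k_0=1-\frac{X^2F_0(1/X)}{pF_0(X)}=\frac{1-p^{-2}}{F_0(X)}\Big(1-\frac{\lambda\sqrt p}{p+1}X\Big).$$
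In every case the local sum is $\beta_p(a,m)(1-p^{-2})/(p+1)$.
\end{proof}

\section{A local identity}\label{sec:local}

We keep $p$ and $\tau$ fixed. Let $n\in\{2,4,6\}$, and let $\xi=(\xi_1,\dots,\xi_n)$ and $z$ be indeterminates. Let $\nu$ run over the partitions with at most $n$ parts which satisfy $\nu_1=\nu_2$, $\nu_3=\nu_4$ and $\nu_5=\nu_6$. Littlewood's identity \cite[I.5, Example 5]{Mac} states that
\begin{equation}\label{eq:littlewood}
\sum_\nu s_\nu(\xi)=\Phi(\xi):=\prod_{i<j}(1-\xi_i\xi_j)^{-1}.
\end{equation}
Write $\nu+(m)$ for $\nu$ with its first part increased by $m$, and consider the power series
\begin{equation}\label{eq:G}
G_n(\xi;z)=\sum_\nu\sum_{m\ge0}\ \sum_{a\ge\nu_3-\nu_1}p^{-m/2}s_{\nu+(m)}(\xi)\,z^{\nu_1}(pz)^a\,\beta_p(\max(a,0),m).
\end{equation}
If $c\le1$, put $Q(\xi)=\prod_i(1-\lambda p^{-1/2}\xi_i+p^{-1}\xi_i^2)$ and $G_n^*=G_n$. If $c\ge2$, put $Q=1$ and $G_n^*=z^{-c}G_n$.

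Below, $S$ runs over the subsets of $[n]=\{1,\dots,n\}$ of even size. We write $\xi_S=\prod_{i\in S}\xi_i$, and $\xi|_S$ for the variables indexed by $S$. The tuple $\xi^S$ is obtained from $\xi$ by inverting those variables.

\begin{lem}\label{lem:identity}
For $n=4$ and $n=6$,
$$Q(\xi)G_n^*(\xi;z)=\kappa_1\sum_S\frac{Q(\xi^S)\Phi(\xi^S)}{1-z\xi_S}.$$
\end{lem}

For $Q=1$ this is a known bounded form of \eqref{eq:littlewood}. We use the method of partial fractions which Macdonald applied to such identities \cite[III.5, Example 5]{Mac}.

\begin{proof}
We show by induction on $n=2,4,6$ that $G_n^*$ is rational in $z$, with simple poles at the points $1/\xi_S$, and that the coefficient of $(1-z\xi_S)^{-1}$ in its partial fraction expansion is
\begin{equation}\label{eq:res}
\kappa_1Q(\xi^S)\Phi(\xi^S)/Q(\xi).
\end{equation}

Let $n=2$ and $y=\xi_1\xi_2$. If $c\ge2$, then $G_2^*=\kappa_1(1-z)^{-1}(1-zy)^{-1}$ and the claim is clear. If $c\le1$, put $x_i=p^{-1/2}\xi_i$ and use
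$$Q\sum_ms_{(m)}(x)U_m=1-x_1x_2,\qquad Q\sum_ms_{(m)}(x)U_{m-1}=x_1+x_2-\lambda x_1x_2 .$$
Let $E=p(1+y)-p^{3/2}\lambda(\xi_1+\xi_2)/(p+1)$. The terms with $a\le0$, $a=1$ and $a\ge2$ contribute to $(1-zy)QG_2$ the amounts $\kappa_0$, $z(E-\kappa_0y)$ and $\kappa_1z^2Q/(1-z)$. Hence
\begin{equation}\label{eq:G2}
QG_2=\kappa_0+\frac{zE}{1-zy}+\frac{\kappa_1z^2Q}{(1-z)(1-zy)}.
\end{equation}
This gives \eqref{eq:res} at $z=1$. Expanding $Q$ shows that $(y-1)E=\kappa_1\big(y^2Q(\xi^{-1})-Q(\xi)\big)$, which gives \eqref{eq:res} at $z=1/y$.

Now let $n=4$ or $6$. In \eqref{eq:G} we remove the factor $(z\xi_{[n]})^{\nu_n}$, and apply the Laplace expansion to the determinant defining the Schur polynomial. This yields
\begin{equation}\label{eq:rec}
G_n^*(\xi;z)=\frac1{1-z\xi_{[n]}}\sum_{|T|=n-2}G_{n-2}^*(\xi|_T;z)\prod_{i\in T,\ j\notin T}(1-\xi_j/\xi_i)^{-1}.
\end{equation}
So the poles are as claimed. Since $G_2^*$ is bounded as $z\to\infty$, the function $G_n^*$ vanishes at $z=\infty$, and the lemma will follow from \eqref{eq:res}. By \eqref{eq:littlewood}, the function $\Phi$ satisfies the same recursion with $z=1$, in any positive even number of variables.

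Suppose $S\ne[n]$. Only the sets $T\supseteq S$ contribute to the pole at $1/\xi_S$, and
$$\Phi\big((\xi|_T)^S\big)=\Phi\big((\xi|_S)^{-1}\big)\,\Phi(\xi|_{T\setminus S})\prod_{i\in S,\ j\in T\setminus S}(1-\xi_j/\xi_i)^{-1}.$$
We insert this and the induction hypothesis into \eqref{eq:rec}. The recursion for $\Phi$ evaluates the sum over $T$, and the coefficient is
$$\kappa_1\frac{Q(\xi^S)}{Q(\xi)}\,\Phi\big((\xi|_S)^{-1}\big)\,\Phi(\xi|_{[n]\setminus S})\prod_{i\in S,\ j\notin S}(1-\xi_j/\xi_i)^{-1}.$$
This is \eqref{eq:res}.

It remains to treat $S=[n]$. The sum of all the coefficients is $G_n^*(\xi;0)$. This equals $\kappa_1$ if $c\ge2$, and $\kappa_0/Q$ if $c\le1$ by Cauchy's identity. We therefore need
\begin{equation}\label{eq:weyl}
\sum_S\Phi(\xi^S)=1,\qquad\sum_SQ(\xi^S)\Phi(\xi^S)=\frac{\kappa_0}{\kappa_1}\quad(c\le1).
\end{equation}
The first identity is the Weyl denominator formula of type $D_n$, and holds also for $n=2$. For the second, let $\Delta=\prod_{i<j}(\xi_i+\xi_i^{-1}-\xi_j-\xi_j^{-1})$. Then $\Delta Q\Phi$ is an antisymmetric Laurent polynomial with all exponents between $1-n$ and $2$. So $\Delta$ times the sum is alternating under the Weyl group of type $D_n$, with exponents at most $n-1$ in absolute value. It must be a multiple of $\Delta$, and the sum is constant.

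To evaluate it, write $Q=\prod_i(1-a_1\xi_i)(1-a_2\xi_i)$, take $a_1,a_2$ generic, and set $\xi_1=1/a_1$ and $\xi_2=1/a_2$. Only the sets $S\supseteq\{1,2\}$ survive. The first identity in $n-2$ variables then gives the value $(1-a_1^2)(1-a_1a_2)(1-a_2^2)$. For $a_1+a_2=\lambda p^{-1/2}$ and $a_1a_2=1/p$, this is $\kappa_0/\kappa_1$.
\end{proof}

We now take $n=6$ and specialize to
\begin{equation}\label{eq:spec}
\xi_i=\alpha_{p,i}p^{1/2-s},\qquad z=p^{-1-w},\qquad e:=\xi_{[6]}=p^{3-6s}.
\end{equation}
Define $I_p(s,w)$ by
\begin{equation}\label{eq:I}
\frac{G_6(\xi;z)}{\beta_p(c,0)(1-pz^2e)}=p^{-cw}L_p(s,\Pi\times\tau)I_p(s,w).
\end{equation}
From here on, a tilde indicates that $\Pi$ has been replaced by $\wt\Pi$.

\begin{lem}\label{lem:I}
For $\re w>C$ and $\re(w+6s-3)>C$, the product $I_\tau(s,w)=\prod_pI_p(s,w)$ is holomorphic and bounded uniformly in $\tau$. It satisfies
$$I_\tau(s,w)=\wt I_\tau(1-s,w+6s-3).$$
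\end{lem}

\begin{proof}
The stated substitution is $\iota:(\xi,z)\mapsto(\xi^{-1},ze)$. It fixes $pz^2e$, and it exchanges the terms $S$ and $[6]\setminus S$ in Lemma \ref{lem:identity}. Hence
$$R_0=QG_6^*\prod_S(1-z\xi_S)$$
is invariant under $\iota$. By the formulas for $G_2^*$ and \eqref{eq:rec}, its product with $\prod_{i<j}(\xi_i-\xi_j)$ is a polynomial. As $R_0$ is symmetric in $\xi$, it is itself a polynomial. Its degree is bounded and its coefficients are $O(p^C)$.

We have
$$I_p=\frac{R(\xi,z)}{(1-pz^2e)\prod_S(1-z\xi_S)},\qquad
R=\begin{cases}R_0/\kappa_0,&c=0,\\ R_0/\big(pz\prod_i(1\mp\xi_i)\big),&c=1,\\ R_0/\kappa_1,&c\ge2,\end{cases}$$
since $Q=L_p(s,\Pi\times\tau)^{-1}\prod_i(1\mp\xi_i)$ when $c=1$. In that case only $a\ge1$ contributes to \eqref{eq:G}. So $G_6$ is divisible by $z$, and it converges for $|\xi_i|<p$ and small $z$. It follows that $R_0$ is divisible by $z\prod_i(1\mp\xi_i)$, which is also invariant under $\iota$.

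Thus in all cases $R$ is an invariant polynomial of bounded degree with coefficients $O(p^C)$. This proves the functional equation. Invariance also forces the coefficient of $z^l$ in $R$ to have degree at most $l$ in each $\xi_i$. In particular $R(\xi,0)$ is constant, and setting $\xi=0$ in \eqref{eq:G} shows that it is $1$. Under \eqref{eq:spec}, every other monomial of $R$, every $z\xi_S$, and $pz^2e$ are
$$O\big(p^C\max(|z|,|ze|)\big)$$
when the maximum is at most $1$. Therefore $I_p$ is holomorphic and equal to $1+O(p^{-2})$ once $\re w$ and $\re(w+6s-3)$ are large enough.
\end{proof}

\section{The double Dirichlet series}\label{sec:series}

Let $A(m,j,k)$ be the multiplicative function with
$$A(p^a,p^b,p^d)=s_{(a+b+d,\,b+d,\,d,\,d,\,0,\,0)}(\alpha_{p,1},\dots,\alpha_{p,6}),$$
so that $A(m,j,k)\ll(mjk)^C$. Put $Z(s,w)=\zeta(6s+w-2)\zeta(6s+2w-2)$. We define a sum of Kloosterman sums, a diagonal term and a spectral moment by
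\begin{align}
\cK(s,w;\phi)&=Z(s,w)\sum_\pm\sum_{m,j,k,r\ge1}\frac{A(m,j,k)\,k^{1-w}\sigma_{-w}(jr)}{(mj^2k^4)^s}\,\frac{S(\pm m,1;r)}r\,\phi\Big(\pm\frac m{r^2}\Big),\label{eq:K}\\
\cD(s,w)&=Z(s,w)\,\zeta(w)\sum_{j,k\ge1}\frac{A(1,j,k)\,k^{1-w}}{(j^2k^4)^s},\notag\\
\cM(s,w;h)&=\int_{\cA}h(\tau_\infty)\,q_\tau^{-w}L(s,\Pi\times\tau)I_\tau(s,w)\,d\tau.\notag
\end{align}
For $\re s>C$ and $\re(3s+w)>C$, the function $(w-1)\cD(s,w)$ is holomorphic. In \eqref{eq:littlewood}, the last two parts of $\nu$ account for a factor $\zeta(6s)$, and so
\begin{equation}\label{eq:residue}
\operatorname*{Res}_{w=1}\cD(s,w)=\zeta(6s-1)L(2s,\Pi,\wedge^2).
\end{equation}

\begin{lem}\label{lem:switch}
Let $\re s>C$ and $\re(s+w/2)>C$. Suppose that $\phi\in C_c^\infty(\mathbb R^\times)$, or that $\phi=\check h$ with $h=g(s,\cdot)\hat\psi$ and $\psi\in C_c^\infty(\mathbb R^\times)$. Then \eqref{eq:K} converges absolutely and locally uniformly, and
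$$\cK(s,w;\phi)=\cK(s+w/2,-w;|y|^{w/2}\phi).$$
\end{lem}

\begin{proof}
Put $b=\max(0,-\re w/2)$, so that $\re s-b>C$. In both cases $\phi(y)\ll|y|^{b+1}$, by Lemma \ref{lem:bessel} and the remark after \eqref{eq:g}. Also $\sigma_{-w}(jr)\ll(jr)^{2b+1/2}$. The trivial bound for the Kloosterman sum now gives convergence. The identity holds term by term, because
$$\sigma_{-w}(jr)=(mj^2)^{-w/2}(m/r^2)^{w/2}\sigma_w(jr),\qquad k^{1-w-4s}=k^{1+w-4(s+w/2)},$$
and the two factors of $Z$ are interchanged.
\end{proof}

\begin{lem}\label{lem:dual}
Let $\re w>C$ and $\re(w+6s-3)>C$. If $h(\rho)\ll|\rho|^{-12\max(0,-\re s)-C}$, then $\cM(s,w;h)$ converges absolutely and locally uniformly. If $h\in\cH_1$ and moreover $\re s>C$, then
$$\wt\cM(1-s,w+6s-3;h)=\cM(s,w;g(s,\cdot)h).$$
\end{lem}

\begin{proof}
By \eqref{eq:FE}, Stirling's formula and the Phragm\'en--Lindel\"of principle,
$$L(s,\Pi\times\tau)\ll(q_\tau|\tau_\infty|^2)^{6\max(0,-\re s)+C}.$$
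Convergence follows from this, Lemma \ref{lem:I} and the polynomial growth of $d\tau$. The identity follows from \eqref{eq:FE} and Lemma \ref{lem:I}.
\end{proof}

\begin{lem}\label{lem:trace}
Let $\re s>C$ and $\re w>C$. For $h\in\cH_1$,
$$\cM(s,w;h)=\cK(s,w;\check h)+\cD(s,w)\int h\,d\rho .$$
If $\phi$ is as in Lemma \ref{lem:bessel}\textup{(a)}, or as in Lemma \ref{lem:bessel}\textup{(c)} with this $w$, then $\cM(s,w;\hat\phi)=\cK(s,w;\phi)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:kuz} with $\ell=d/(d,j)$, multiply by
$$Z(s,w)\,d^{-w}k^{1-w}A(m,j,k)(mj^2k^4)^{-s},$$
and sum over $d,m,j,k\ge1$. Everything converges absolutely. Since $\ell\mid r$ is equivalent to $d\mid jr$, the right side is as stated.

On the left, the sum for fixed $\tau$ is an Euler product. Write $d,m,j,k$ now for exponents of $p$, and expand the local factor of $\zeta(6s+w-2)$ as $\sum_l(ze)^l$. We put $a=d-j$ and $(\nu_1,\nu_3,\nu_5)=(j+k+l,\,k+l,\,l)$. Comparing with \eqref{eq:G}, we find that the factor at $p$ is the left side of \eqref{eq:I}.
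\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

Define five points $u_j=(s_j,w_j)$, depending on $(s,w)$, by
\begin{gather*}
u_0=\big(\tfrac32-2s-\tfrac w2,\ 6s+2w-3\big),\qquad u_1=\big(2s+\tfrac w2-\tfrac12,\ 3-6s-w\big),\\
u_2=(1-s,\ 6s+w-3),\qquad u_3=(s,w),\qquad u_4=\big(s+\tfrac w2,\ -w\big).
\end{gather*}
The reflection of Lemma \ref{lem:dual} exchanges $u_0$ with $u_1$, and $u_2$ with $u_3$. That of Lemma \ref{lem:switch} exchanges $u_1$ with $u_2$, and $u_3$ with $u_4$. Note also that $s_0+w_0/2=s_4$.

Starting from the function $\phi$ in the definition of $W$, put
\begin{gather*}
\phi_2=P(s,\cB)\phi,\qquad\phi_1=|y|^{w_2/2}\phi_2,\qquad h_0=g(s_0,\cdot)\hat\phi_1,\\
h_3=g(s,\cdot)\hat\phi_2,\qquad\phi_4=|y|^{-w_4/2}\check h_3 .
\end{gather*}
The functions $\phi_1$ and $\phi_2$ have fixed compact support and are entire in $(s,w)$. Since $\hat\phi_2=P(s,t^2)\hat\phi$, we have $\int h_3\,d\rho=W(s)$, and $h_3\in\cH_N$ for $\re s>C$.

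Fix $C_1$ much larger than all the preceding constants $C$, and let $N$ be much larger than $C_1$. Each row of the following table gives a function on a tube over a convex open subset of the $(\re s,\re w)$-plane. That subset lies in the open sector spanned by the two vectors in the last column.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|l|l}
&\text{region}&\text{function}&\text{sector}\\ \hline
1&\re s_4,\ \re s_0>C_1&\cK(u_0;\check h_0)+\cD(u_0)\int h_0\,d\rho&(-1,2),\ (-1,4)\\
2&\re w_0,\ \re w_1>C_1&\wt\cM(u_1;\hat\phi_1)&(-1,3),\ (-1,6)\\
3&\re s_1,\ \re s_2>C_1&\wt\cK(u_1;\phi_1)=\wt\cK(u_2;\phi_2)&(-1,4),\ (0,1)\\
4&\re w_2,\ \re w_3>C_1&\wt\cM(u_2;\hat\phi_2)&(-1,6),\ (1,0)\\
5&\re s_3,\ \re s_4>C_1&\cK(u_3;\check h_3)+\cD(u_3)W(s)&(0,1),\ (1,-2)\\
6&\text{see \eqref{eq:six}}&\cM(u_4;\hat\phi_4)+\cD(u_3)W(s)&(1,0),\ (5,-12)
\end{array}$$
The sixth region is
\begin{equation}\label{eq:six}
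C_1+12\max(0,-\re s_4)<\re w_4<N.
\end{equation}

Each function becomes holomorphic after multiplication by $(w-1)(w_0-1)$. For rows 1 to 5 this follows from Lemmas \ref{lem:switch} and \ref{lem:dual} and the properties of $\cD$. In row 6 we have $\re w<-C_1$ and $\re(6s+2w)=\re(w_4+6s_4)>C_1$. So $\re s$ and $\re(3s+w)$ exceed $C_1/2$, which makes $\cD(u_3)$ holomorphic and places $h_3$ in $\cH_N$. Lemma \ref{lem:bessel}(c) then gives $\hat\phi_4(\rho)\ll|\rho|^{10-\re w_4}$, and Lemma \ref{lem:dual} applies to $\cM(u_4;\hat\phi_4)$.

The sectors show that two regions meet only if they are consecutive, and consecutive regions do meet. On the intersection of regions $j+1$ and $j+2$, both coordinates of $u_j$ have real part greater than $C_1$. The two functions agree there by Lemma \ref{lem:trace} at $u_j$. For $j=0$ and $j=3$ we combine it with the identity of Lemma \ref{lem:dual}, and for $j=4$ with the identity $\cK(u_3;\check h_3)=\cK(u_4;\phi_4)$ of Lemma \ref{lem:switch}.

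After multiplication by $(w-1)(w_0-1)$, the six functions therefore define one holomorphic function $F(s,w)$ on a tube with connected base $\Omega$. By Bochner's theorem \cite[Theorem 2.5.10]{Ho}, such a function extends holomorphically to the tube over the convex hull of $\Omega$.

Regions 1 and 5 contain rays in the opposite directions $(-1,2)$ and $(1,-2)$. So the convex hull, being open, is a union of lines on which $\re s_4$ is constant. On the region \eqref{eq:six}, $\re s_4$ takes every value greater than $(C_1-N)/12$. Hence $F$ is holomorphic for
$$\re(s+w/2)>(C_1-N)/12.$$
In particular $F(s,1)$ is holomorphic for $\re s>-N/20$. For large $\re s$, row 5 and \eqref{eq:residue} give
$$F(s,1)=(6s-2)\,\zeta(6s-1)L(2s,\Pi,\wedge^2)W(s).$$
This proves the proposition. \qed

\section{Proof of Theorem \ref{thm:GL3}}\label{sec:GL3}

By \eqref{eq:triple} it is enough to treat the degree $15$ function. If $\pi$ is self-dual, it is the adjoint lift of a form on $GL(2)$ \cite{Ra}. The function is then the Rankin--Selberg convolution of $\pi$ with the normalized symmetric fourth power of that form \cite{Kim2}, and the theorem holds.

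Assume that $\pi\not\cong\wt\pi$, and let $\Pi$ be the collection of local parameters of $\Sym^2\pi$. The bounds of Jacquet and Shalika \cite{JS} give $|\re\mu_{v,i}|<1$. We check the hypotheses of Theorem \ref{thm:main}.

Kim and Shahidi \cite[Theorem A]{KS} proved that for cuspidal $\tau$, the product $\pi\boxtimes\tau$ is an isobaric automorphic representation of $GL(6)$, with the expected parameter at every place. For Eisenstein $\tau$ this is clear. Since $\wedge^2\pi=\wt\pi$,
$$\Lambda(s,\Pi\times\tau)=\frac{\Lambda(s,\pi\times(\pi\boxtimes\tau))}{\Lambda(s,\wt\pi\times\tau)}.$$
The numerator and denominator have finite order and finitely many poles. As $\pi$ is unramified, their epsilon factors are the ninth and third powers of $\varepsilon(\frac12,\tau)q_\tau^{1/2-s}$, and $\varepsilon(\frac12,\tau)=\pm1$. This proves \eqref{eq:FE}, and shows that the quotient has finite order if it is entire. By \eqref{eq:FE} and the symmetry between $\pi$ and $\wt\pi$, it remains to show that $\Lambda(s,\Pi\times\eta)$ is holomorphic for $\re s\ge1/2$. Here $\eta$ is either a cuspidal $\tau\in\cA$ or a primitive Dirichlet character.

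Let $\Sigma$ be the set of places, possibly including $\infty$, at which $\eta$ is not spherical. The local factors at $\Sigma$ have no poles with $\re s\ge1/2$. Indeed, they are trivial except for unramified twists of the Steinberg representation and the discrete series, where the argument is shifted by at least $1/2$, and for odd parity at infinity, where it is shifted by $1$. So we may work with the product $\Lambda^\Sigma$ over the places outside $\Sigma$.

We use an observation of Kim \cite[Proposition 2.1]{Kim1}; see also \cite[\S2]{KS}. Let $\sigma$ be a cuspidal representation, with central character of finite order, of a maximal Levi subgroup of a split group. If $\sigma$ is not fixed by the relative long Weyl element, then the global intertwining operator is holomorphic for $\re s\ge0$. The local intertwining operators have no zeros, as one sees from sections supported in the open cell. The Gindikin--Karpelevich formula therefore shows that
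\begin{equation}\label{eq:LS}
\prod_j\frac{\Lambda^\Sigma(js,\sigma,r_j)}{\Lambda^\Sigma(1+js,\sigma,r_j)}
\end{equation}
is holomorphic for $\re s\ge0$, where the $r_j$ are the graded pieces of the dual nilradical. They are listed in \cite{Sh2}.

For a character $\eta$, take the Levi subgroup $GL(3)\times GL(1)$ of $GSpin(7)$. There is one piece, and it gives $\Lambda^\Sigma(s,\Pi\times\eta)$. If $\sigma$ were fixed, then $\pi\cong\wt\pi\otimes\eta^{\pm1}$. This would make $\eta$ unramified at every prime, hence trivial, contrary to our assumption.

For cuspidal $\tau$, take the Levi subgroup of $F_4$ of type $A_2\times A_1$ whose pieces have dimensions $12$, $6$ and $2$. Let $\sigma$ be the pullback of $\pi\otimes\tau$ from the adjoint group $PGL(3)\times PGL(2)$. Replacing $\pi$ by $\wt\pi$ in $\sigma$ if necessary, the three $L$-functions are
$$\Lambda^\Sigma(s,\Pi\times\tau),\qquad\Lambda^\Sigma(s,\wt\pi\times\wt\pi)/\Lambda^\Sigma(s,\pi),\qquad\Lambda^\Sigma(s,\tau).$$
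The Weyl element exchanges $\pi$ and $\wt\pi$, so it does not fix $\sigma$. The last two functions are holomorphic and nonzero for $\re s\ge1$ by \cite{JS,Sh1}, since $\pi\not\cong\wt\pi$.

In both cases \eqref{eq:LS} shows that $\Lambda^\Sigma(s,\Pi\times\eta)/\Lambda^\Sigma(s+1,\Pi\times\eta)$ is holomorphic for $\re s\ge1/2$. Starting from the half-plane of absolute convergence and moving left in steps of $1$, we conclude that $\Lambda^\Sigma(s,\Pi\times\eta)$ is holomorphic there. Theorem \ref{thm:main} now applies. \qed

\appendix
\section{Proofs of Lemmas \ref{lem:bessel} and \ref{lem:W}}\label{app}

We use two standard estimates for Bessel functions \cite{Wa}. For unitary $\rho$ and $j=0,1$,
\begin{equation}\label{eq:Jbound}
(y\partial_y)^j\cJ_\rho(y)\ll|\rho|^2(|y|+|y|^{-1}).
\end{equation}
Next, let $y>0$ and $\im t$ be bounded, with $t$ away from the zeros of $\cosh\pi t$. The power series gives
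\begin{equation}\label{eq:series}
\frac{(y\partial_y)^jJ_{2it}(4\pi\sqrt y)}{\cosh\pi t}\ll(1+|t|)^{O(1)}y^{-\im t},
\end{equation}
and the same holds for $I_{2it}$.

\begin{proof}[Proof of Lemma \ref{lem:bessel}]
The transform of $\cB^n\phi$ is $t^{2n}\hat\phi$. Together with \eqref{eq:Jbound} and \eqref{eq:series}, this proves (a).

For $|y|\ge1$, the differential equation and \eqref{eq:Jbound} give $(y\partial_y)^j\cJ_\rho(y)\ll|\rho|^{j+2}|y|^{1+j/2}$, which proves (b) in this range. For the other range, put $h^\pm(t)=\frac12(h(t,1)\pm h(t,-1))$ and $x=4\pi\sqrt y$. Then
\begin{equation}\label{eq:contour}
\begin{split}
\check h(y)&=\frac i\pi\int_{\mathbb R}J_{2it}(x)\frac{t\,h^+(t)}{\cosh\pi t}\,dt+\sum_k\frac{(k-1)i^k}\pi h(t_k)J_{k-1}(x),\\
\check h(-y)&=\frac i\pi\int_{\mathbb R}I_{2it}(x)\frac{t\,h^-(t)}{\cosh\pi t}\,dt.
\end{split}
\end{equation}
Move both contours to $\im t=-B$. In the first line, the pole at each $t_k$ that we cross cancels the term of weight $k$. In the second there are no poles, because $h^-(t_k)=0$. For $0<y\le 1$, what remains is $O(y^B)$, as are its derivatives under $y\partial_y$. This proves (b).

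For (c), take $n=\lceil\re w/2\rceil-4$. By (b), $\cB^n\phi$ is $O(|y|^5)$ for $|y|\le1$ and $O(|y|^{-2})$ for $|y|\ge1$. Integration by parts produces no boundary terms, and \eqref{eq:Jbound} gives $\hat\phi(\rho)\ll|\rho|^{2-2n}\le|\rho|^{10-\re w}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:W}]
Fix $s$ and put $f(\rho)=P(s,t^2)g(s,\rho)$. With $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ we have
$$f(t,1)=P(s,t^2)\prod_{j=1}^6\prod_\pm\frac{\Gamma_{\mathbb R}(s+\mu_j\pm it)}{\Gamma_{\mathbb R}(1-s-\mu_j\pm it)}.$$
If this had no poles with $\re(it)$ large, the multisets $\{s+\mu_j\}$ and $\{1-s-\mu_j\}$ would agree modulo $2$. Summing would give $6s\in\mathbb Z$. Hence $f^\pm$ has a pole in the lower half-plane for some choice of sign. With that sign, take $\phi(y)=\psi(\pm y/X)$, where $\psi\in C_c^\infty(0,\infty)$ and $X\to0$.

Now $W(s)$ is given by the corresponding line of \eqref{eq:contour}, with $h=f$ and with the Bessel function of order $2it$ replaced by
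$$\sum_{n\ge0}\frac{(\mp1)^n(4\pi^2X)^{it+n}}{2\,n!\,\Gamma(n+1+2it)}\int_0^\infty\psi(y)y^{it+n}\frac{dy}y .$$
The resulting integrand decays rapidly in horizontal strips. Call a point of the lower half-plane singular if it is a pole of $f^\pm$, or a point $t_k$ at which the residue is not cancelled by a term of weight $k$. Let $a$ be the least value of $\re(it)$ at a singular point. Moving the contour just past this height gives, for some $\delta>0$,
$$W(s)=\sum_{t}X^{it}R_t(\log X)+O(X^{a+\delta}).$$
Here $t$ runs over the finitely many singular points with $\re(it)=a$, and the $R_t$ are polynomials.

Take $\psi\ge0$ nonzero and supported so close to $1$ that $\int\psi(y)y^{it}\,dy/y\ne0$ at all these points. Then no $R_t$ is zero. If a pole of $f^\pm$ falls on some $t_k$, the integrand has a multiple pole there, and the term of weight $k$ cannot cancel the resulting logarithm. So the sum is not $O(X^{a+\delta})$, and $W(s)\ne0$ for some $X$.
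\end{proof}

\begin{thebibliography}{99}
\bibitem{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.
\bibitem{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019), 1109--1177.
\bibitem{BFH1} D. Bump, S. Friedberg and J. Hoffstein, \emph{On some applications of automorphic forms to number theory}, Bull. Amer. Math. Soc. 33 (1996), 157--175.
\bibitem{BFH2} D. Bump, S. Friedberg and J. Hoffstein, \emph{Sums of twisted $GL(3)$ automorphic $L$-functions}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004, 131--162.
\bibitem{CPS} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $GL_n$, II}, J. Reine Angew. Math. 507 (1999), 165--188.
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982), 219--288.
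\bibitem{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003), 297--360.
\bibitem{Ge} J. R. Getz, \emph{On triple product $L$-functions}, arXiv:1912.01405.
\bibitem{GGHL} J. R. Getz, M. P. Gu, C.-H. Hsu and S. Leslie, \emph{On triple product $L$-functions and the fiber bundle method}, arXiv:2503.21648.
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{JS} H. Jacquet and J. A. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981), 499--558, 777--815.
\bibitem{Kim1} H. H. Kim, \emph{Langlands--Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions}, Canad. J. Math. 51 (1999), 835--849.
\bibitem{Kim2} H. H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003), 139--183.
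\bibitem{KS} H. H. Kim and F. Shahidi, \emph{Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$}, Ann. of Math. 155 (2002), 837--893.
\bibitem{La} R. P. Langlands, \emph{Problems in the theory of automorphic forms}, Lecture Notes in Math. 170, Springer, 1970, 18--61.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{Ra} D. Ramakrishnan, \emph{An exercise concerning the selfdual cusp forms on $GL(3)$}, Indian J. Pure Appl. Math. 45 (2014), 777--785.
\bibitem{Sh1} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981), 297--355.
\bibitem{Sh2} F. Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. 127 (1988), 547--584.
\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge Univ. Press, 1944.
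\end{thebibliography}

\end{document}
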